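\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Fock}{\mathfrak F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}

\title{Universality of the Airy and Dyson limits for tagged particles in interacting one-dimensional gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60K35; Secondary 60B20, 82B10, 81V70}
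\keywords{Tagged particle, Dyson Brownian motion, Airy line ensemble, Tracy--Widom law, Lieb--Liniger gas}

\begin{document}

\begin{abstract}
We study a trapped one-dimensional gas of bosons or spinless fermions with a general repulsive short-range pair interaction, together with the diffusion defined by its ground state. We prove that the extreme particles converge to the Airy line ensemble. In particular, the rightmost particle has Tracy--Widom fluctuations. At low positive temperature, the limit is the crossover law associated with the KPZ equation. Between the edge and the bulk, the particles converge to the infinite-dimensional Dyson model at $\beta=2$, whose singular Gaussian scaling limit was identified by Osada and Suzuki. We assume neither integrability, nor convexity, nor weak coupling. The results apply, for example, to the trapped Lieb--Liniger gas at every repulsive coupling.
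\end{abstract}

\maketitle

\section{Introduction}

How much of the motion of a tagged particle in a one-dimensional system depends on the details of the interaction? For Brownian motions conditioned never to meet, that is, for the Dyson model at $\beta=2$, this motion is known precisely. In the bulk, Spohn~\cite{Sp87} showed that the variance of the displacement grows like $\pi^{-2}\log t$. Osada and Suzuki~\cite{OS} recently proved that the rescaled displacement converges to a singular Gaussian field. At the edge, the extreme particles are described by the Airy line ensemble~\cite{PS,TW,CH}.

These results rest on determinantal formulas, which hold because the Dyson model is the ground-state diffusion of \emph{free} fermions. The formulas are lost when a pair potential is added. The resulting processes describe the world lines of one-dimensional quantum gases and the steps of a crystal surface~\cite{Sp99}. The Airy limit has nevertheless been predicted to persist, by Ferrari, Pr\"ahofer and Spohn~\cite{FPS} for crystal steps and by St\'ephan~\cite{St} for quantum gases, on the grounds that the density vanishes at the edge. The obstacle to a proof is that the edge is attached to a strongly interacting bulk whose state is unknown. For $N$ particles, the bulk energy is of order $N$, while the law of the last particle is decided by energies of order $N^{-2/3}$.

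In this paper we prove the prediction for continuum gases with repulsive interactions that decay faster than $r^{-2}$. We also show that the Dyson model itself is a universal limit of these gases.

\bigskip
\paragraph{\bf Main results}
For $\eps>0$ and $n\ge0$, consider the Hamiltonian
\begin{equation}\label{e:H}
 \sum_{i=1}^n\Bigl(-\frac12\partial_i^2+U(\eps x_i)-\mu\Bigr)
 +\sum_{i<j}\Bigl(V(|x_i-x_j|)+g\,\delta(x_i-x_j)\Bigr),
\end{equation}
defined by its quadratic form on symmetric functions of $n$ real variables. We allow $g\in[0,\infty]$. The value $g=\infty$ stands for the Dirichlet condition at $x_i=x_j$, and describes spinless fermions~\cite{Gi}. We make two assumptions.
\begin{itemize}
\item[(V)] The function $V:(0,\infty)\to[0,\infty)$ is measurable and locally bounded. There are $c_0,C_0,\sigma>0$ such that $V(r)\le C_0r^{-2-\sigma}$ for $r\ge C_0$, and either $g\ge c_0$ or $V\ge c_0$ on $(0,c_0)$.
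\item[(U)] We have $U\in C^1(\R)$ and $\liminf_{|x|\to\infty}U(x)/|x|>0$. There is $x_*$ with $U(x_*)=\mu$, $U'(x_*)>0$ and $U>\mu$ on $(x_*,\infty)$.
\end{itemize}
The data $V,g,U,\mu$ stay fixed as $\eps\downarrow0$. This is the usual thermodynamic limit in a trap, in which the middle of the cloud has density of order one. The case $V=0$, $0<g<\infty$ is the trapped Lieb--Liniger gas.

Let $H_\eps$ be the direct sum of the operators~\eqref{e:H} over $n$. Let $E$ be its lowest eigenvalue, $N$ a particle number at which $E$ is attained, and $\Psi\ge0$ a normalised $N$-particle ground state. The \emph{ground-state diffusion} $X_1(t)\ge\dots\ge X_N(t)$ is the stationary Markov process with
\begin{equation}\label{e:fdd}
 \E\prod_{j=0}^mF_j(X(t_j))
 =\bigl\langle\Psi,F_0e^{-(t_1-t_0)(H_\eps-E)}F_1\cdots e^{-(t_m-t_{m-1})(H_\eps-E)}F_m\Psi\bigr\rangle
\end{equation}
for $t_0<\dots<t_m$. Away from collisions it solves $\mathrm dX=\nabla\log\Psi(X)\dd t+\mathrm dB$. For $V=0$, $g=\infty$ and $U(x)=x^2/2$, it is the stationary $N$-particle Dyson Brownian motion at $\beta=2$.

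Let $(\mathcal A_k)_{k\ge1}$ be the stationary Airy line ensemble. It is the ordered family of continuous paths whose space-time correlations are given by the extended Airy kernel~\cite{PS,CH}. Families of paths will carry the topology of locally uniform convergence of each path.

\begin{thm}[Edge scaling limit]\label{t:airy}
Assume \textup{(V)} and \textup{(U)}, and put $\lambda=(2\eps U'(x_*))^{-1/3}$. As $\eps\downarrow0$,
$$
 \Bigl(\frac{X_k(2\lambda^2t)-x_*/\eps}{\lambda}\Bigr)_{k\ge1,\ t\in\R}
 \ \Longrightarrow\ \bigl(\mathcal A_k(t)\bigr)_{k\ge1,\ t\in\R}.
$$
In particular, $(X_1(0)-x_*/\eps)/\lambda$ converges in law to the GUE Tracy--Widom distribution.
\end{thm}

Neither the centring nor the scale depends on the interaction. The same holds at positive temperature.

\begin{thm}[Positive temperature]\label{t:temp}
Assume \textup{(V)} and \textup{(U)}, take $\lambda$ as above, and fix $b\in(0,\infty)$. Let $x_1\ge x_2\ge\cdots$ be the positions in the Gibbs state proportional to $\exp(-b\lambda^2H_\eps)$. As $\eps\downarrow0$, the point process $\{(x_k-x_*/\eps)/\lambda\}_k$ converges in law to the determinantal process with kernel
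$$
 K_b(x,y)=\int_\R\frac{\Ai(x+s)\Ai(y+s)}{1+e^{-bs/2}}\dd s .
$$
Moreover, $\mathbb P(x_1\le x_*/\eps+\lambda a)\to\det(1-K_b)_{L^2(a,\infty)}$ for every $a\in\R$.
\end{thm}

The last determinant is the crossover law of the KPZ equation. Up to an affine change of variable, it is the distribution function of the narrow-wedge solution plus an independent Gumbel variable~\cite{ACQ,DLMS15}.

We now return to the ground state and move inwards from the edge. Let $(Y_i)_{i\in\Z}$ be the stationary infinite-dimensional Dyson Brownian motion at $\beta=2$ and density one,
$$
 \mathrm dY_i=\lim_{r\to\infty}\sum_{j:\,0<|Y_i-Y_j|<r}\frac{\mathrm dt}{Y_i-Y_j}+\mathrm dB_i ,
$$
labelled increasingly with $Y_0(0)\le0<Y_1(0)$. Its paths are continuous and never collide, and its correlations are given by the extended sine kernel; see~\cite[Section~2.1]{OS}.

\begin{thm}[Universality of the Dyson model]\label{t:dyson}
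Assume \textup{(V)} and \textup{(U)}. Let $x_\eps<x_*$ satisfy $\eps^{2/3}\ll x_*-x_\eps\ll1$, and put $\lambda=\pi(2\mu-2U(x_\eps))^{-1/2}$. Let $Y^\eps_i$ be the paths $t\mapsto(X_k(\lambda^2t)-x_\eps/\eps)/\lambda$, relabelled increasingly so that $Y_0^\eps(0)\le0<Y_1^\eps(0)$. Then $(Y^\eps_i)_{i\in\Z}\Longrightarrow(Y_i)_{i\in\Z}$ as $\eps\downarrow0$.
\end{thm}

Combining this with~\cite[Theorem~1.2]{OS} gives the following.

\begin{cor}
Let $u_1,\dots,u_n>0$. As first $\eps\downarrow0$ and then $\alpha\downarrow0$,
$$
 \Bigl(\frac{\pi\,(Y_0^\eps(u_j/\alpha)-Y_0^\eps(0))}{\sqrt{\log(1/\alpha)}}\Bigr)_{j\le n}
 \Longrightarrow(G(u_j))_{j\le n},
$$
where $G$ is the centred Gaussian field with $\E[G(u)G(v)]=\frac12+\frac12\1_{\{u=v\}}$.
\end{cor}

\smallskip
\paragraph{\bf Ideas of the proofs.}
We never approximate the ground state or its energy. We show instead that the \emph{real-time dynamics} near the edge converges to that of free fermions. Positivity of $H_\eps-E$, or the KMS condition at positive temperature, then leaves only one possible limiting state.

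After rescaling, the Hamiltonian $H$ has a pair interaction of range $1/\lambda$ and a one-body part that converges to an operator $h$. At the edge, $h=\frac12(-\partial^2+y)$. In Section~\ref{s:local} we remove the particles of a given region and apply the variational principle to those that remain. This bounds the energy in the region by the \emph{excess} free energy of the state, and the unknown bulk contribution cancels exactly.

In Section~\ref{s:comm} we introduce fermionic creation operators $a^*(f)$, for bosons as well as for fermions. Their commutator with the interaction is not small, and need not even be defined. We therefore replace them by $\chi a^*(f)\chi$, where $\chi$ excludes close pairs near the support of $f$. A Hardy inequality shows that a logarithmic cut-off costs almost nothing. The main estimate, Proposition~\ref{p:comm}, says that
$$
 [H,\chi a^*(f)\chi]=a^*(hf)+o(1)
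$$
as a form on vectors of bounded local energy.

In Section~\ref{s:free} we integrate this relation in time. If $f$ has negative energy for $h$, then $a^*(f)\Psi$ has negative energy for $H-E$ in the limit, so it must vanish. Likewise $a(f)\Psi$ vanishes in the limit if $f$ has positive energy. These two facts identify the Fermi sea. Section~\ref{s:paths} upgrades the result to convergence of labelled paths.

\smallskip
\paragraph{\bf Further literature}
For fermions without interaction, edge universality with respect to the trap is known; see Eisler~\cite{Ei}, Bornemann~\cite{Bo} and Deleporte--Lambert~\cite{DL}. The kernel $K_b$ was obtained in that setting in~\cite{Jo,DLMS15,LW}. For interacting dilute gases, Lieb--Seiringer--Yngvason~\cite{LSY} and Agerskov--Reuvers--Solovej~\cite{ARS} derived the free-fermion behaviour of the ground state energy. Kawamoto--Osada~\cite{KO} proved dynamical universality for logarithmic interactions. Aggarwal--Huang~\cite{AH} characterised the Airy line ensemble among ensembles with the exact Brownian Gibbs property, which our processes do not have. We are not aware of an earlier proof of the Tracy--Widom limit for the trapped Lieb--Liniger gas at finite coupling.

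Several of our tools are classical. The passage between bosons and fermions is due to Girardeau~\cite{Gi}. Localisation in Fock space is taken from~\cite{Le}, and the weighted semigroup bound in Section~\ref{s:paths} is Davies' method~\cite{Da}. The principle that a free fermionic dynamics determines its ground and KMS states is standard for operator algebras~\cite[Sections~5.2--5.3]{BR}. We adapt it here to dynamics that converge only on vectors of bounded local energy.

\subsection*{Notation}
We work in $\Fock=\bigoplus_{n\ge0}L^2(\{x_1>\dots>x_n\})$, and $\int$ without a domain is the integral over the union of these chambers. Symmetric extension identifies $\Fock$ with the bosonic Fock space. Sobolev regularity and contact terms always refer to this extension. Inner products are antilinear in the first variable. A \emph{state} is a density matrix, and quadratic forms are extended linearly to states.

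The number of particles in a set $I$ is $n_I$. An integer $J$ also denotes the interval $[J,J+1)$. Constants $c,C$ do not depend on $\lambda$, and $o(1)$ refers to $\lambda\to\infty$.

\section{Local energy estimates}\label{s:local}

\subsection{Dilute sequences}
The three theorems are instances of one statement about rescaled Hamiltonians.

\begin{defs}
A \emph{dilute sequence} is a sequence of operators $H=H_\lambda$ on $\Fock$, with $\lambda\to\infty$, given by the forms
$$
 q(\Phi)=\int\Bigl(\frac12\sum_i|\partial_i\Phi|^2+\sum_iu_\lambda(x_i)|\Phi|^2+\sum_{i<j}W(x_i-x_j)|\Phi|^2\Bigr),
 \qquad W=\lambda^2V(\lambda|\cdot|)+\lambda g\,\delta .
$$
The pair $(V,g)$ may change along the sequence, but it satisfies (V) with fixed constants. Each $u_\lambda$ is continuous and grows at least linearly at infinity. Finally, $u_\lambda(y)\ge-C(1+|y|)$, and $u_\lambda\to u$ locally uniformly.
\end{defs}

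The form domain consists of the $H^1$ functions for which all terms are finite. The limiting operator $h=-\frac12\partial^2+u$ is essentially self-adjoint on $C_c^\infty(\R)$, because $u\ge-C(1+|y|)$; see~\cite[Section~X.5]{RS}.

Fix $b\in(0,\infty]$. If $b<\infty$, let $\omega$ be the Gibbs state of $H$ at inverse temperature $b$, and put $\gamma=(1+e^{bh})^{-1}$. If $b=\infty$, let $\omega$ be given by a ground state $\Psi\ge0$ with a definite particle number, and put $\gamma=\1_{\{h<0\}}$. In the latter case we assume that $0$ is not an eigenvalue of $h$.

\begin{thm}\label{t:general}
Along every dilute sequence, the following hold for the vague topology.
\begin{enumerate}
\item The point configuration under $\omega$ converges in law to the determinantal process with kernel $\gamma$.
\item If $b=\infty$, the configurations of the ground-state diffusion at finitely many times converge jointly in law. The limit depends only on $h$.
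\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{s:local}--\ref{s:free}. Throughout, $\lambda$ is large.

\subsection{Local repulsion}
For a set $I\subset\R$, define the local energy
$$
 \cT_I(\Phi)=\int\sum_{i:\,x_i\in I}\Bigl(|\partial_i\Phi|^2+\sum_{j\ne i}W(x_i-x_j)|\Phi|^2\Bigr).
$$
Let $d_i=\min_{j\ne i}|x_i-x_j|$ and $w_i=(d_i+1/\lambda)^{-2}\1_{\{d_i\le1\}}$.

\begin{lem}\label{l:rep}
Let $J\in\Z$, let $I$ be a bounded interval, and let $I^+$ be the $4$-neighbourhood of $I$. Then
\begin{align}
 \|n_J\Phi\|^2&\le C\bigl(\cT_J(\Phi)+\|\Phi\|^2\bigr),\label{e:excl}\\
 \int\sum_{i:\,x_i\in I}w_i|\Phi|^2&\le C\,\cT_{I^+}(\Phi).\label{e:hardy}
\end{align}
\end{lem}

\begin{proof}
\noindent\emph{Step 1: one variable.}
Let $K$ be an interval of length $\ell$, and let $z\in K$. For $A\subset K$ of positive length,
$$
 \int_K|\varphi|^2\le\frac{2\ell}{|A|}\int_A|\varphi|^2+2\ell^2\int_K|\varphi'|^2 .
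$$
The same holds with $|\varphi(z)|^2$ in place of the average over $A$. Use the second version if $g\ge c_0$. Otherwise take $A=\{y\in K:|y-z|<c_0/\lambda\}$. This gives
\begin{equation}\label{e:poinc}
 \int_K\bigl(|\varphi'|^2+W(\cdot-z)|\varphi|^2\bigr)\ge c\min\{\ell^{-2},\lambda/\ell,\lambda^2\}\int_K|\varphi|^2 .
\end{equation}
The entry $\lambda^2$ may be omitted if $g\ge c_0$. If $\varphi(z)=0$, the inequality holds without the term $W$.

\smallskip
\noindent\emph{Step 2: proof of~\eqref{e:excl}.}
Consider the configurations with $n\ge2$ given particles in $J$. Cut $J$ into $\lfloor n/2\rfloor$ equal cells, and fix the cell of each particle. At least $n/2$ particles share their cell with another one. Apply~\eqref{e:poinc} in the variable of each of them. On this part of the configuration space, the energy is then at least $cn\min\{n^2,\lambda n,\lambda^2\}$ times the squared norm.

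This gives the lower bound $cn^2$ if $g\ge c_0$ or $n\le\lambda^2$. In the remaining case, cut $J$ into $O(\lambda)$ cells shorter than $c_0/\lambda$. We find at least $cn^2/\lambda$ pairs at distance less than $c_0/\lambda$. Each of them contributes $c_0\lambda^2$, which again suffices.

\smallskip
\noindent\emph{Step 3: proof of~\eqref{e:hardy}.}
Fix all particles except the $i$th, and regard $\Phi$ as a function $\varphi$ of $y=x_i$. Choose a maximal $(1/\lambda)$-separated subset $Z$ of the other positions, so that $\operatorname{dist}(y,Z)\le d_i+1/\lambda$. For $z\in Z$, let $K_z$ be the set of points within distance $2$ of $z$ for which $z$ is a nearest point of $Z$. Hardy's inequality on each side of $z$ gives
$$
 \int_{K_z}\frac{|\varphi|^2}{(|y-z|+1/\lambda)^2}
 \le C\int_{K_z}|\varphi'|^2+C\lambda^2\int_{|y-z|<1/(2\lambda)}|\varphi|^2 .
$$
Bound the last term by~\eqref{e:poinc} with $\ell=1/\lambda$. The intervals $K_z$ have disjoint interiors. Sum over those that meet $I$, integrate in the other variables, and sum over $i$.
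\end{proof}

By~\eqref{e:excl} and the growth of $u_\lambda$, for each $\lambda$ we have $H\ge\dG(-\frac14\partial^2+c_\lambda|y|+1)-C_\lambda$. Here $\dG$ denotes bosonic second quantisation. Hence $e^{-tH}$ is trace class for all $t>0$, and the state $\omega$ exists.

\subsection{Localisation}
Let $S(\varrho)$ be the von Neumann entropy of a state $\varrho$. The free energy $q(\varrho)-S(\varrho)/b$ is minimised by $\omega$; the entropy term is absent if $b=\infty$. Let $D(\varrho)\ge0$ be the excess of the free energy over its minimum.

\begin{lem}\label{l:local}
For every state $\varrho$ of finite energy and every $y_0\in\Z$,
\begin{equation}\label{e:local}
 \sum_Je^{-2|J-y_0|}\bigl(\cT_J(\varrho)+\Tr n_J^2\varrho\bigr)\le C\bigl(D(\varrho)+(1+|y_0|)^2\bigr).
\end{equation}
If in addition $u_\lambda(y)\ge c_1y$ for $y\ge0$, with a fixed $c_1>0$, then $\omega(n_{(M,\infty)})\le C/M$ for all large $M$.
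\end{lem}

\begin{proof}
\noindent\emph{Step 1: removing particles.}
Let $\theta,\bar\theta\ge0$ be Lipschitz functions with $\theta^2+\bar\theta^2=1$. The isometry $f\mapsto\theta f\oplus\bar\theta f$ induces an isometry $\Fock\to\Fock\otimes\Fock$ of bosonic Fock spaces. Let $\varrho_\theta$ and $\varrho_{\bar\theta}$ be the two marginals of the image of $\varrho$. The $k$-particle reduced density matrix of $\varrho_\theta$ is that of $\varrho$ multiplied on both sides by $\theta^{\otimes k}$, and likewise for $\bar\theta$; see~\cite{Le}. Subadditivity gives $S(\varrho)\le S(\varrho_\theta)+S(\varrho_{\bar\theta})$. Since $D(\varrho_{\bar\theta})\ge0$, we obtain
\begin{equation}\label{e:remove}
 q(\varrho)-q(\varrho_{\bar\theta})\le D(\varrho)+S(\varrho_\theta)/b .
\end{equation}
We bound the left-hand side from below using
$$
 \tfrac12|\varphi'|^2-\tfrac12|(\bar\theta\varphi)'|^2\ge\tfrac14\theta^2|\varphi'|^2-(\theta'^2+\bar\theta'^2)|\varphi|^2,
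 \qquad
 1-\bar\theta(x)^2\bar\theta(y)^2\ge\tfrac12\bigl(\theta(x)^2+\theta(y)^2\bigr).
$$

For the entropy, take $m(y)=1+\kappa|y-y_0|$ with $\kappa>0$, and put $k=-\frac1{16}\partial^2+m$. The Gibbs variational principle for the free Bose gas $\dG(k)$ gives $S(\varrho_\theta)/b\le\Tr\dG(k)\varrho_\theta+C$, where $C$ does not depend on $y_0$.

Let $\cT_{\theta^2}$ be the local energy with the weight $\theta(x_i)^2$ in place of $\1_I(x_i)$, and let $\rho$ be the one-particle density of $\varrho$. Inserting the above bounds in~\eqref{e:remove}, we find
\begin{equation}\label{e:IMS}
 \frac18\cT_{\theta^2}(\varrho)+\int_\R\theta^2(u_\lambda-m)\rho\le D(\varrho)+C+C\int_\R(\theta'^2+\bar\theta'^2)\rho .
\end{equation}

\smallskip
\noindent\emph{Step 2: proof of~\eqref{e:local}.}
Take $\kappa=1$ and $\theta=\frac12e^{-|y-y_0|}$, so that $|\theta'|,|\bar\theta'|\le\theta$. Put $v_J=1+|J-y_0|+\sup_J\max(-u_\lambda,0)$. By~\eqref{e:IMS} and~\eqref{e:excl}, the left-hand side of~\eqref{e:local} is finite and at most
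$$
 C\Bigl(D(\varrho)+1+\sum_Je^{-2|J-y_0|}v_J\Tr n_J\varrho\Bigr).
$$
Young's inequality absorbs the last sum, at the price of $C\sum_Je^{-2|J-y_0|}v_J^2$. This is at most $C(1+|y_0|)^2$.

\smallskip
\noindent\emph{Step 3: the right tail.}
Under the additional assumption, $v_J\le C(1+|J-y_0|)$ whenever $y_0\ge0$. Step~2 then gives $\omega(n_J)\le C$ uniformly in $J\ge0$. Apply~\eqref{e:IMS} to $\omega$, with $m=1+c_1|y|/2$, with $\theta=0$ on $(-\infty,M-1]$, and with $\theta=1$ on $[M,\infty)$. The right-hand side is bounded, and $u_\lambda-m\ge c_1M/4$ on the support of $\theta$.
\end{proof}

\section{An approximate commutation relation}\label{s:comm}

For $y\in\R$ and $f\in L^2(\R)$, define
$$
 (a_y\Phi)(x)=(-1)^{\#\{i:\,x_i>y\}}\,\Phi(x\cup\{y\}),\qquad a(f)=\int_\R\overline{f(y)}\,a_y\dd y .
$$
These are the usual annihilation operators when $\Fock$ is identified with the \emph{fermionic} Fock space. They satisfy the canonical anticommutation relations, and $\|a(f)\|=\|f\|_2$. We write $a^\#$ for either $a$ or $a^*$. Let $\partial a_y\Phi$ be the derivative in $y$ away from the points $x_i$. Then
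$$
 \int\sum_{i:\,x_i\in I}|\partial_i\Phi|^2=\int_I\|\partial a_y\Phi\|^2\dd y .
$$

Fix an integer $L\ge1$ and put $I_k=[-L-k,L+k]$. Constants may now depend on $L$. Our errors are measured by the form
$$
 \cE(\Phi)=\|\Phi\|^2+\cT_{I_6}(\Phi)+\sum_J(1+|J|)^{-3-\sigma}\|n_J\Phi\|^2 .
$$
Lemma~\ref{l:local} shows that
\begin{equation}\label{e:Ebound}
 \cE(\varrho)\le C\bigl(1+D(\varrho)\bigr).
\end{equation}

Let $\eta(r)$ be $0$ for $r\le\lambda^{-2/3}$, be $1$ for $r\ge\lambda^{-1/3}$, and be affine in $\log r$ in between. With $\zeta(y)=\min\{1,\operatorname{dist}(y,I_1)\}$, set
$$
 \chi(x)=\min_{i<j}\max\bigl\{\eta(|x_i-x_j|),\zeta(x_i),\zeta(x_j)\bigr\}.
$$
We put $\chi=1$ if there are fewer than two particles. Thus $\chi$ vanishes when two particles in $I_1$ are within distance $\lambda^{-2/3}$. Its gradient involves only the particles in $I_2$.

\begin{prop}\label{p:comm}
Let $f\in C_c^\infty((-L,L))$ and $T=\chi a(f)\chi$. Let $\Theta,\Phi$ be vectors in the form domain with finitely many nonzero components. Then $T^\#\Phi$ is in the form domain, and
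\begin{gather}
 \cE(T^\#\Phi)\le C\cE(\Phi),\qquad
 \|(1-\chi)\Phi\|^2+\|(T^\#-a^\#(f))\Phi\|^2\le o(1)\,\cE(\Phi),\label{e:close}\\
 \bigl|q(\Theta,T^*\Phi)-q(T\Theta,\Phi)-\langle\Theta,a^*(hf)\Phi\rangle\bigr|
 \le o(1)\,\cE(\Theta)^{1/2}\cE(\Phi)^{1/2}.\label{e:comm}
\end{gather}
The factors $o(1)$ do not depend on $\Theta$ or $\Phi$.
\end{prop}

\begin{proof}
Split the total interaction as $\mathcal W^\circ+\mathcal W'$, where $\mathcal W^\circ$ collects the pairs with both particles outside $I_0$. Define $q^\circ$ and $\cT^\circ$ like $q$ and $\cT$, but keeping only these pairs.

\smallskip
\noindent\emph{Step 1: pointwise bounds.}
Put $G=1+\sum_{i:\,x_i\in I_2}w_i+\sum_J(1+|J|)^{-3-\sigma}n_J^2$. We claim that
\begin{equation}\label{e:point}
 (1-\chi)^2+|\nabla\chi|^2+\1_{\{\chi>0\}}\mathcal W'\le o(1)\,G .
\end{equation}
Where $\chi<1$, the minimum defining $\chi$ is attained at a pair in $I_2$ at some distance $r<\lambda^{-1/3}$. For this pair, $w_i\ge\lambda^{2/3}/4$. If $\eta'(r)\ne0$, then also $w_i\ge(2r)^{-2}$ and $|\eta'(r)|=3/(r\log\lambda)$. Hence the first two terms are at most $C(\log\lambda)^{-2}G$ almost everywhere.

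On $\{\chi>0\}$, every pair in $\mathcal W'$ is at distance $r\ge\lambda^{-2/3}$. There is no contact term, and (V) gives $W(r)\le C_0\lambda^{-\sigma}r^{-2-\sigma}$. For the pairs inside $I_1$, convexity gives
$$
 (x_i-x_{i+k})^{-2}\le k^{-3}\sum_{l=i}^{i+k-1}(x_l-x_{l+1})^{-2}.
$$
These pairs therefore contribute at most $C\lambda^{-\sigma/3}\sum_{i:\,x_i\in I_1}(w_i+1)$. The other pairs contribute at most
$$
 C\lambda^{-\sigma}\sum_J(1+|J|)^{-2-\sigma}n_{I_0}n_J
 \le C\lambda^{-\sigma}\sum_J\Bigl((1+|J|)^{-1-\sigma}n_{I_0}^2+(1+|J|)^{-3-\sigma}n_J^2\Bigr).
$$
This proves~\eqref{e:point}. By~\eqref{e:hardy}, we also have $\int G|\Phi|^2\le C\cE(\Phi)$.

\smallskip
\noindent\emph{Step 2: the operators $a^\#(f)$ on cut-off vectors.}
Let $Y=\chi\Phi$. It vanishes near all collisions located in $I_1$, so $y\mapsto a_yY$ belongs to $H^1(I_1;\Fock)$. The vectors $Z=a^\#(f)Y$ are $H^1$ in each chamber, and
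\begin{equation}\label{e:pull}
 \partial a_y\,a^*(f)Y=f'(y)Y-a^*(f)\,\partial a_yY,\qquad
 \partial a_y\,a(f)Y=-a(f)\,\partial a_yY .
\end{equation}
Indeed, $a^*(f)Y=\sum_i(-1)^{i-1}f(x_i)Y(x\setminus\{x_i\})$ can be differentiated term by term. Differentiating $a(f)Y$ produces boundary terms only at collisions in the support of $f$, where $Y=0$.

Both vectors $Z$ vanish at collisions located in $I_1$. For $a^*(f)Y$ at $x_i=x_{i+1}$, the terms $i$ and $i+1$ cancel, and all other terms vanish.

The operators $a^\#(f)$ change only the configuration in $I_0$. They therefore commute with the pair terms of $\mathcal W^\circ$, including contact terms and, if $g=\infty$, the Dirichlet condition. Together with~\eqref{e:pull} and Step~1, this gives
$$
 \cT^\circ_{I_6}(Z)\le C\bigl(\cT_{I_6}(Y)+\|Y\|^2\bigr)\le C\cE(\Phi).
$$
The proof of~\eqref{e:hardy} applies to $Z$ with $\cT^\circ$ in place of $\cT$. At a point $z\in I_1$ we use $\varphi(z)=0$. At a point $z\notin I_1$, the interaction used in~\eqref{e:poinc} belongs to $\mathcal W^\circ$. Finally, $\|n_JZ\|\le\|f\|_2(\|n_JY\|+\|Y\|)$. Altogether,
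\begin{equation}\label{e:Z}
 \cT^\circ_{I_6}(Z)+\int G|Z|^2\le C\cE(\Phi).
\end{equation}
Since $T^\#\Phi=\chi Z$, the bounds~\eqref{e:point} and~\eqref{e:Z} show that this vector is in the form domain and that~\eqref{e:close} holds.

\smallskip
\noindent\emph{Step 3: the commutator.}
For $Z=a^*(f)\chi\Phi$, the product rule gives
$$
 q(\Theta,\chi Z)-q^\circ(\chi\Theta,Z)
 =\frac12\int\nabla\chi\cdot\bigl(Z\nab\overline\Theta-\overline\Theta\nabla Z\bigr)+\int\chi\,\mathcal W'\,\overline\Theta Z .
$$
By Cauchy--Schwarz, \eqref{e:point} and~\eqref{e:Z}, this is $o(1)\cE(\Theta)^{1/2}\cE(\Phi)^{1/2}$. In the same way, $q(T\Theta,\Phi)$ equals $q^\circ(a(f)\chi\Theta,\chi\Phi)$ up to such an error.

Put $Y'=\chi\Theta$ and $Y=\chi\Phi$. By~\eqref{e:pull},
$$
 \langle\partial a_yY',\partial a_ya^*(f)Y\rangle-\langle\partial a_ya(f)Y',\partial a_yY\rangle
 =f'(y)\langle\partial a_yY',Y\rangle .
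$$
Integrating by parts in $y$, we see that the integral of the right-hand side is $\langle Y',a^*(-f'')Y\rangle$. The one-body potential contributes $\langle Y',a^*(u_\lambda f)Y\rangle$, and $\mathcal W^\circ$ contributes nothing. Thus
$$
 q^\circ(Y',a^*(f)Y)-q^\circ(a(f)Y',Y)=\bigl\langle Y',a^*(-\tfrac12f''+u_\lambda f)Y\bigr\rangle .
$$
Since $u_\lambda f\to uf$ in $L^2$, the estimate~\eqref{e:comm} follows from~\eqref{e:close}.
\end{proof}

\section{Convergence to free fermions}\label{s:free}

\subsection{The real-time dynamics}
Let $(\Psi_m)$ be an orthonormal eigenbasis of $H$ with definite particle numbers and eigenvalues $E_m$. Write $\omega(B)=\sum_mp_m\langle\Psi_m,B\Psi_m\rangle$. If $b=\infty$, the weights $p_m$ are concentrated on $\Psi$. For a bounded operator $B$, put
$$
 B_{lm}=\langle\Psi_l,B\Psi_m\rangle,\qquad \alpha_t(B)=e^{itH}Be^{-itH},\qquad \|B\|_\omega^2=\omega(B^*B).
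$$
We also use the measure $\nu_B=\sum_{l,m}p_m|B_{lm}|^2\delta_{E_l-E_m}$, whose mass is $\|B\|_\omega^2$.

For $\kappa\in C_c^\infty(\R)$, write $\kappa(s)=\int\check\kappa(t)e^{its}\dd t$ and define $B^\kappa=\int\check\kappa(t)\alpha_t(B)\dd t$. Then $(B^\kappa)_{lm}=\kappa(E_l-E_m)B_{lm}$ and $\|B^\kappa\|\le\|\check\kappa\|_1\|B\|$.

Let $B=(B_\lambda)$ be a norm-bounded sequence. We call it \emph{band-limited} if $B_{lm}=0$ whenever $|E_l-E_m|$ exceeds some fixed constant. We call it \emph{tight} if the measures $\nu_B$ are tight. Fix $\kappa_1\in C_c^\infty(\R)$ with $0\le\kappa_1\le1$ and $\kappa_1=1$ near $0$, and put $\kappa_\Lambda=\kappa_1(\cdot/\Lambda)$. Then $B$ is tight if and only if
$$
 \lim_{\Lambda\to\infty}\limsup_{\lambda\to\infty}\|B-B^{\kappa_\Lambda}\|_\omega=0 .
$$
Tightness is preserved by sums, by $\alpha_t$, and by approximation in $\limsup_\lambda\|\cdot\|_\omega$.

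\begin{lem}\label{l:band}
If $B$ is band-limited, then $\sum_mp_m\,\cE(\alpha_t(B)\Psi_m)\le C$ uniformly in $t$ and $\lambda$.
\end{lem}

\begin{proof}
The sequence $\alpha_t(B)$ has the same norm and band as $B$, so we may take $t=0$. If $b=\infty$, the vector $B\Psi$ has bounded excess energy, and~\eqref{e:Ebound} applies.

If $b<\infty$, let $\varrho$ be the Gibbs density matrix, and choose $\kappa$ equal to $e^{bs/2}$ on the band. Then $B\varrho^{1/2}=\varrho^{1/2}B^\kappa$, so $B\varrho B^*\le\|B^\kappa\|^2\varrho$. Now use~\eqref{e:Ebound} with $D(\varrho)=0$.
\end{proof}

If $B$ is band-limited, each $B\Psi_m$ is a finite combination of eigenvectors. Proposition~\ref{p:comm} therefore applies to it.

\begin{prop}\label{p:dyn}
Let $B$ be tight, $f\in L^2(\R)$ and $t\in\R$. Then $a^\#(f)B$ is tight, and
$$
 \bigl\|\bigl(\alpha_t(a^\#(f))-a^\#(e^{ith}f)\bigr)B\bigr\|_\omega\longrightarrow0 .
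$$
\end{prop}

\begin{proof}
By approximation, we may assume that $B$ is band-limited. Then $[H,B]$ is norm-bounded, since it is of the form $B^\kappa$.

\smallskip
\noindent\emph{Step 1: tightness.}
By density, assume $f\in C_c^\infty$, and let $T$ be as in Proposition~\ref{p:comm}. Put $X=T^*B$ and $\Phi=B\Psi_m$. Applying~\eqref{e:comm} with $\Theta=T^*\Phi$ gives
$$
 q(X\Psi_m)-E_m\|X\Psi_m\|^2=\langle TT^*\Phi,[H,B]\Psi_m\rangle+O(\cE(\Phi)).
$$
Averaging over $m$ and using Lemma~\ref{l:band}, we find $\int s\,\nu_X(\mathrm ds)\le C$.

If $b=\infty$, the measure $\nu_X$ is supported in $[0,\infty)$. If $b<\infty$, then $p_m(E_m-E_l)_+\le p_l/b$, so
$$
 \int_{s<0}|s|\,\nu_X(\mathrm ds)\le b^{-1}\sum_{l,m}p_l|X_{lm}|^2\le\|X\|^2/b .
$$
In both cases $\int|s|\,\nu_X(\mathrm ds)\le C$, so $X$ is tight. By~\eqref{e:close}, so is $a^*(f)B$. The same argument applies to $TB$ and $a(f)B$.

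\smallskip
\noindent\emph{Step 2: weak convergence.}
Let $B'$ be another band-limited sequence, and set $\ell_t(f)=\omega(B'^*\alpha_t(a^*(f))B)$. This is linear in $f$, and $|\ell_t(f)|\le C\|f\|_2$.

Let $f\in C_c^\infty$. The derivative of $\omega(B'^*\alpha_t(T^*)B)$ is the average over $m$ of
$$
 i\,q(\Theta,T^*\Phi)-i\,q(T\Theta,\Phi),\qquad \Theta=e^{-itH}B'\Psi_m,\quad\Phi=e^{-itH}B\Psi_m .
$$
Proposition~\ref{p:comm} and Lemma~\ref{l:band} therefore give, locally uniformly in $t$,
$$
 \ell_t(f)=\ell_0(f)+i\int_0^t\ell_s(hf)\dd s+o(1).
$$
By asymptotic equicontinuity, every subsequence has a further subsequence along which $\ell_t(f)\to\langle v_t,f\rangle$ for all $t$ and all $f\in L^2$. The function $v_t$ is bounded and weakly continuous. It satisfies $\frac{\mathrm d}{\mathrm dt}\langle v_t,f\rangle=i\langle v_t,hf\rangle$ for $f\in C_c^\infty$, and hence for all $f$ in the domain of $h$. Thus $\langle v_t,f\rangle=\langle v_0,e^{ith}f\rangle$.

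Put $R=\alpha_t(a^*(f))-a^*(e^{ith}f)$. We have shown that $\omega(B'^*RB)\to0$. Exchanging $B$ and $B'$ and conjugating gives the same for $R^*$.

\smallskip
\noindent\emph{Step 3: strong convergence.}
Choose $B'=(R^\#B)^{\kappa_\Lambda}$ in Step~2. This gives $\int\kappa_\Lambda\dd\nu_{R^\#B}\to0$ for every $\Lambda$. By Step~1, $R^\#B$ is tight, because $\alpha_t(a^\#(f))B=\alpha_t(a^\#(f)\alpha_{-t}(B))$. Hence $\|R^\#B\|_\omega\to0$.
\end{proof}

A \emph{polynomial} will mean a polynomial $A$ in operators $a^\#(f_j)$, with $f_j\in L^2(\R)$ independent of $\lambda$. Let $\tau_t(A)$ be obtained by replacing each $f_j$ by $e^{ith}f_j$. By induction on the degree, Proposition~\ref{p:dyn} shows that every polynomial is tight, and that
\begin{equation}\label{e:poly}
 \|\alpha_t(A)-\tau_t(A)\|_\omega\longrightarrow0 .
\end{equation}

\subsection{Identification of the state}
Let $\omega_\gamma$ be the quasi-free state defined by
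$$
 \omega_\gamma\bigl(a^*(f_1)\cdots a^*(f_n)a(g_m)\cdots a(g_1)\bigr)=\delta_{nm}\det\bigl[\langle g_i,\gamma f_j\rangle\bigr].
$$

\begin{prop}\label{p:state}
For every polynomial $A$, we have $\omega(A)\to\omega_\gamma(A)$.
\end{prop}

\begin{proof}
Let $\kappa\in C_c^\infty(\R)$. By~\eqref{e:poly} and dominated convergence,
\begin{equation}\label{e:smear}
 \|a^*(f)^\kappa-a^*(\kappa(h)f)\|_\omega\to0,\qquad
 \|(a^*(f)^\kappa)^*-a(\kappa(h)f)\|_\omega\to0 .
\end{equation}

Suppose first that $b=\infty$. If $\kappa$ is supported in $(-\infty,0)$, then $a^*(f)^\kappa$ lowers the energy, and so it annihilates $\Psi$. If $\kappa$ is supported in $(0,\infty)$, the same is true of its adjoint. Since $0$ is not an eigenvalue of $h$, we conclude from~\eqref{e:smear} and density that
$$
 \|a^*(\gamma f)\Psi\|+\|a((1-\gamma)f)\Psi\|\longrightarrow0,\qquad f\in L^2(\R).
$$
Decompose each factor of $A$ according to $\gamma$. Using the anticommutation relations, move the operators $a^*(\gamma f)$ and $a((1-\gamma)f)$ to the right and their adjoints to the left. Only the scalar term survives in the limit, and it equals $\omega_\gamma(A)$.

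Suppose now that $b<\infty$. Comparing matrix elements gives $\omega(X^\kappa B)=\omega(BX^{\kappa'})$ for bounded $X$ and $B$, where $\kappa'(s)=e^{-bs}\kappa(s)$. Let $f$ have compact spectral support for $h$, and let $B$ be a monomial of odd degree. By~\eqref{e:smear},
$$
 \omega\bigl(a^*(e^{bh}f)B\bigr)=\omega\bigl(Ba^*(f)\bigr)+o(1)
 =\omega\bigl(\{a^*(f),B\}\bigr)-\omega\bigl(a^*(f)B\bigr)+o(1).
$$
Replace $f$ by $\gamma f$. We obtain $\omega(a^*(f)B)=\omega(\{a^*(\gamma f),B\})+o(1)$, and this extends to all $f\in L^2$ by density. The anticommutator has lower degree, and this recursion is the row expansion of the determinant defining $\omega_\gamma$. Monomials that change the particle number have expectation zero in both states. Induction on the degree completes the proof.
\end{proof}

\subsection{Local observables}
Let $F$ be multiplication by $\prod_i(1+\varphi(x_i))$, where $-1\le\varphi\le0$ is continuous and supported in a compact interval $I$.

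\begin{lem}\label{l:obs}
There are polynomials $F_m$ with $\|F_m\|\le1$ such that, for every tight $B$,
$$
 \lim_{m\to\infty}\limsup_{\lambda\to\infty}\|(F-F_m)B\|_\omega=0 .
$$
Moreover, $F_m\to F$ strongly on the Fock space $\Fock(I)$ over $L^2(I)$.
\end{lem}

\begin{proof}
Let $(e_j)_{j\ge0}$ be the cosine basis of $L^2(I)$. Let $\Pi_m$ be the projection onto the vectors in which all fermionic modes $e_j$ with $j\ge m$ are empty. The operators $F$ and $\Pi_m$ act only on the first factor of $\Fock=\Fock(I)\otimes\Fock(\R\setminus I)$. On that factor, $\Pi_m$ has finite rank and increases to the identity.

Choose $L$ with $I\subset I_0$, and put $Y=\chi\Phi$. Since $y\mapsto a_yY$ belongs to $H^1(I;\Fock)$,
$$
 \|(1-\Pi_m)Y\|^2\le\sum_{j\ge m}\|a(e_j)Y\|^2\le\frac C{m^2}\int_I\|\partial a_yY\|^2\dd y\le\frac C{m^2}\cE(\Phi).
$$
By~\eqref{e:close} and Lemma~\ref{l:band}, we get $\lim_m\limsup_\lambda\|(1-\Pi_m)B\|_\omega=0$ for band-limited $B$. The same then holds for tight $B$.

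View $\Pi_mF\Pi_m$ as an operator on the Fock space of the first $m$ modes. It conserves the particle number, and it is a polynomial $F_m$ in the $a^\#(e_j)$ with $j<m$. For $k\le m$,
$$
 \|(F-F_m)\Pi_k\|=\|(1-\Pi_m)F\Pi_k\|.
$$
This tends to zero as $m\to\infty$, because $\Pi_k$ has finite rank on $\Fock(I)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
(1) By Fatou's lemma and~\eqref{e:local}, $\Tr\1_I\gamma\1_I\le\liminf\omega(n_I)<\infty$. A quasi-free state with this property is given on $\Fock(I)$ by a density matrix, and it satisfies $\omega_\gamma(F)=\det(1+\varphi\,\1_I\gamma\1_I)$; see~\cite[Section~5.2]{BR} and~\cite{Ly}. Proposition~\ref{p:state} and Lemma~\ref{l:obs} give $\omega(F)\to\omega_\gamma(F)$. This is convergence of the Laplace functionals.

(2) Let $\mathcal V$ be the class of sequences of vectors $\Phi_\lambda$ such that, for every $\delta>0$, some polynomial $A$ satisfies $\limsup\|\Phi_\lambda-A\Psi\|<\delta$. By Proposition~\ref{p:state}, $\langle\Psi,\Phi_\lambda\rangle$ converges for every sequence in $\mathcal V$. By Lemma~\ref{l:obs}, $\mathcal V$ is preserved by $F$.

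The class $\mathcal V$ is also preserved by $e^{-t(H-E)}$, where $E$ is the ground state energy. Indeed, since $H-E\ge0$,
$$
 e^{-t(H-E)}A\Psi=\int_\R\alpha_s(A)\Psi\,\frac{t\dd s}{\pi(t^2+s^2)} .
$$
By~\eqref{e:poly} and dominated convergence, we may replace $\alpha_s(A)$ by $\tau_s(A)$. The resulting operator-valued integral is a norm limit of polynomials.

It follows that the joint Laplace functionals~\eqref{e:fdd} converge. The configurations are tight by~\eqref{e:local}, so they converge jointly in law. Finally, two dilute sequences with the same $h$ can be interleaved to form a single dilute sequence. Their limits therefore coincide.
\end{proof}

\section{Scaling limits for tagged particles}\label{s:paths}

\subsection{Tightness of paths}
In the next lemma, $X_k$ denotes the $k$th particle from the right in the ground-state diffusion of a dilute sequence.

\begin{lem}\label{l:tight}
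For $M,t_0>0$ and $s,t\in[-t_0,t_0]$,
$$
 \sum_k\E\Bigl[\1_{\{|X_k(0)|\le M\}}\,|X_k(t)-X_k(s)|^4\Bigr]\le C_{M,t_0}|t-s|^2 .
$$
\end{lem}

\begin{proof}
Let $\psi$ be a bounded function on the chamber with $|\nabla\psi|\le1$, and let $r\in\R$. We have $\operatorname{Re}q(e^{r\psi}\Phi,e^{-r\psi}\Phi)\ge q(\Phi)-\frac{r^2}2\|\Phi\|^2$. Hence
$$
 \|e^{-r\psi}e^{-t(H-E)}e^{r\psi}\|\le e^{r^2t/2}.
$$
Apply this in~\eqref{e:fdd} to truncations of $\psi=x_k$, and use Fatou's lemma. With $\phi(y)=e^{-|y|}$ and $0\le s<t\le t_0$, we get
$$
 \E\Bigl[\phi(X_k(0))\,e^{r(X_k(s)-X_k(0))+r'(X_k(t)-X_k(s))}\,\phi(X_k(t))\Bigr]
 \le e^{r^2s/2+r'^2(t-s)/2}\,\E\,\phi(X_k(0))^2 .
$$
Now combine this with the elementary bounds
$$
 \1_{\{|X_k(0)|\le M\}}\le e^{2M}\phi(X_k(0))\phi(X_k(t))e^{|X_k(t)-X_k(0)|},
 \qquad z^4\le24(t-s)^2\cosh\frac z{\sqrt{t-s}} .
$$
The $k$th term of the sum is then at most $C(t-s)^2\,\E\,\phi(X_k(0))^2$. The sum over $k$ of the last expectation is bounded by~\eqref{e:local}. Negative times follow from reversibility and the triangle inequality.
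\end{proof}

By Kolmogorov's criterion for $\ell^4$-valued processes, the diffusion has continuous paths. Moreover, the paths that start in $[-M,M]$ have a common modulus of continuity on compact time intervals, in probability and uniformly in $\lambda$.

\subsection{The edge}
To identify the limits in Theorem~\ref{t:general}(2), we use the free case $V=0$, $g=\infty$ in a harmonic trap. This is the stationary Dyson Brownian motion. Its correlations converge to those of the extended Airy kernel at the edge, and to those of the extended sine kernel at the centre~\cite{TW}. These two scalings are dilute sequences with $u(y)=y/2$ and $u=-\pi^2/2$, respectively. In our time units, the limits are $\{\mathcal A_k(t/2)\}_k$ and $\{Y_i(t)\}_i$.

\begin{proof}[Proof of Theorems~\ref{t:airy} and~\ref{t:temp}]
In the variable $y=(x-x_*/\eps)/\lambda$, the operators $\lambda^2H_\eps$ have the one-body potential
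$$
 u_\lambda(y)=\lambda^2\bigl(U(x_*+\eps\lambda y)-\mu\bigr).
$$
By (U), we have $U(x)-\mu\ge-C|x-x_*|$ for all $x$, and $U(x)-\mu\ge c(x-x_*)$ for $x\ge x_*$. Since $\eps\lambda^3=1/(2U'(x_*))$, we obtain a dilute sequence with $u(y)=y/2$. It also satisfies the additional assumption of Lemma~\ref{l:local}.

The operator $h=\frac12(-\partial^2+y)$ has no eigenvalues. It is diagonalised by the functions $\Ai(\cdot+s)$, with energy $-s/2$. Thus $\gamma$ has kernel $K_b$ when $b<\infty$.

By the tail bound in Lemma~\ref{l:local}, no particle escapes to $+\infty$. Vague convergence therefore implies convergence of any fixed number of rightmost points. Theorem~\ref{t:temp} now follows from Theorem~\ref{t:general}(1). For $b=\infty$, Theorem~\ref{t:general}(2) and the free case give the finite-dimensional distributions in Theorem~\ref{t:airy}. Lemma~\ref{l:tight} gives tightness of each path.
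\end{proof}

\subsection{The Dyson model}

\begin{proof}[Proof of Theorem~\ref{t:dyson}]
The assumptions on $x_\eps$ give $\lambda\to\infty$ and $\eps\lambda^3\to0$. In the variable $y=(x-x_\eps/\eps)/\lambda$, the one-body potential is
$$
 u_\lambda(y)=-\frac{\pi^2}2+\lambda^2\bigl(U(x_\eps+\eps\lambda y)-U(x_\eps)\bigr).
$$
It converges locally uniformly to $-\pi^2/2$, and it is at least $-C(1+|y|)$. By Theorem~\ref{t:general}(2) and the free case, the unlabelled configurations converge in finite-dimensional distributions to those of $(Y_i)$.

The sine process has infinitely many points on each side of the origin. Hence each $Y_i^\eps$ is defined with probability tending to one, and $Y_i^\eps(0)$ is tight. By Lemma~\ref{l:tight}, the family $(Y_i^\eps)$ is tight. Let $(\widetilde Y_i)$ be a subsequential limit, taken jointly with the configurations at rational times.

Apply Lemma~\ref{l:tight} with the times $0$ and $t$ exchanged. With high probability, the particles that lie in a given compact set at time $t$ lay in a larger compact set at time $0$. Their labels are therefore tight. It follows that $\sum_i\delta_{\widetilde Y_i(t)}$ is the whole limiting configuration at each rational time $t$.

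We may thus couple $(\widetilde Y_i)$ with $(Y_i)$ so that $\widetilde Y_i(t)=Y_{i+m(t)}(t)$ at all rational times, for some integers $m(t)$ with $m(0)=0$. Both families are continuous, and $(Y_i)$ is strictly ordered at all times. Hence $m$ is constant near every real time, and so $m=0$. This proves that $\widetilde Y=Y$.
\end{proof}

\begin{rem}[Scope of the results]
The decay exponent $2$ in (V) cannot be included. For $V(r)=\frac\beta2(\frac\beta2-1)r^{-2}$ with $\beta>2$ and a harmonic trap, $\Psi^2$ is the Gaussian $\beta$-ensemble. Its rightmost particle follows the Tracy--Widom law of index $\beta$~\cite{RRV}.

We fix the chemical potential rather than the particle number. Theorems~\ref{t:airy} and~\ref{t:dyson} therefore concern those $N$ at which the $N$-particle ground state energy touches its convex envelope. We do not treat the other values of $N$, if there are any. Nor do we treat the limit $t\to\infty$ at a fixed positive density, where the constant in the logarithmic law is predicted to depend on the interaction~\cite{Sp99}.
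\end{rem}

\end{document}
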